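\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SoS}{\operatorname{SoS}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GOE}{\operatorname{GOE}}

\title{Linear-degree Sum of Squares lower bounds\\ for the Sherrington--Kirkpatrick Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Sum of Squares (SoS) relaxations need linear degree to improve on the spectral bound for the Sherrington--Kirkpatrick Hamiltonian. For every $\eps>0$ there is $\delta>0$ such that, with high probability, the relaxation of degree $\delta n$ has value at least $(2-\eps)n^{3/2}$. The previous lower bound, due to Ghosh, Jeronimo, Jones, Potechin and Rajendran, reached degree $n^{\delta}$ for a small constant $\delta$. We also prove a lower bound for Tensor PCA that matches the known tradeoff between degree and certified value up to logarithmic factors.

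Both results follow from a general theorem on pseudo-calibrated moment matrices. Its proof reveals the input along a Brownian path and bounds the sum of the squares of the negative eigenvalues by Gr\"onwall's inequality. It uses no graph matrices.
\end{abstract}

\section{Introduction}

A certification algorithm for a maximization problem returns an upper bound on the optimum that is valid for every input. The Sum of Squares hierarchy provides such an algorithm for each degree $D$, through a semidefinite program of size $n^{O(D)}$. For random inputs, a basic question is how large $D$ must be before the hierarchy improves on the simplest spectral bound.

We study this question over the hypercube. For a polynomial $p$ and an even integer $D\ge\deg p$, let $\SoS_D(p)$ be the value of the degree-$D$ relaxation of $\max_{x\in\{\pm1\}^n}p(x)$. The definition is recalled in Section~\ref{sec:prelim}.

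\subsection{A summary of the main results}

\paragraph{The Sherrington--Kirkpatrick Hamiltonian.}
Let $W\sim\GOE(n)$, that is, $W=(A+A^\top)/\sqrt2$ where $A$ has independent standard Gaussian entries. The maximum of $x^\top Wx$ over the hypercube is $(2P^*+o(1))n^{3/2}$ with high probability, where $2P^*\approx1.526$ \cite{Tal}. The top eigenvalue of $W$ certifies the bound $(2+o(1))n^{3/2}$.

Ghosh, Jeronimo, Jones, Potechin and Rajendran \cite{GJJPR} proved that SoS does no better up to degree $n^\delta$, for some small $\delta>0$. This is the first of the main SoS lower bounds in Rajendran's thesis \cite[Section 4.1]{Raj}, which poses the problem of raising the degree to $\widetilde\Omega(n)$ \cite[Section 8.4]{Raj}. We solve this problem with no logarithmic loss.

\begin{theorem}\label{thm:sk}
For every $\eps>0$ there is $\delta>0$ such that, with probability $1-o(1)$ over $W\sim\GOE(n)$,
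\[
\SoS_D(x^\top Wx)\ge(2-\eps)\,n^{3/2}\qquad\text{for all even }2\le D\le\delta n .
\]
In particular, $\SoS_D(x^\top Wx)=(2+o(1))n^{3/2}$ with high probability whenever $D=o(n)$.
\end{theorem}

The order of the degree is optimal, because the relaxation of degree $2n$ is exact. Theorem~\ref{thm:sk} is a consequence of the following bound for the Planted Boolean Vector problem. Here $\Pi_V$ is the orthogonal projector onto $V$.

\begin{theorem}\label{thm:pbv}
For all $\gamma,\eps\in(0,1)$ there is $\delta>0$ such that the following holds. If $V\subseteq\R^n$ is a uniformly random subspace of dimension $\lceil\gamma n\rceil$, then with probability $1-e^{-\Omega(n)}$ we have $\SoS_D(x^\top\Pi_Vx)\ge(1-\eps)n$ for all even $2\le D\le\delta n$.
\end{theorem}

\paragraph{Tensor PCA.}
The same method applies to the certification problem for a Gaussian tensor.

\begin{theorem}\label{thm:tpca}
For every integer $k\ge2$ there is $c_k>0$ such that the following holds. Let $A\in\R^{[n]^k}$ have independent standard Gaussian entries, and let $D$ be even with $k\le D\le c_kn$. With probability $1-e^{-\Omega(n)}$,
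\[
n^{-k/2}\,\SoS_D\big(\langle A,x^{\otimes k}\rangle\big)\ \ge\ c_k\,\frac{n^{k/4}}{\big(D\log(en/D)\big)^{k/4-1/2}} .
\]
\end{theorem}

After the rescaling $x\mapsto x/\sqrt n$, this is also a lower bound for the relaxation over the unit sphere, with the constraint $\|x\|^2=1$ satisfied exactly. It matches the upper bound $n^{k/4}\operatorname{polylog}(n)/D^{k/4-1/2}$ of Bhattiprolu, Guruswami and Lee \cite{BGL} up to logarithmic factors.

\subsection{Our approach}

We start from pseudo-calibration \cite{BHK}, which proposes a signed density $h$ on the hypercube. The task is to show that its moment matrix is positive semidefinite (PSD) up to a negligible error. The proofs in \cite{BHK,GJJPR,PR} expand this matrix into graph matrices and bound the terms of the expansion. We use a different argument.

We reveal the Gaussian input along a Brownian path. The density then becomes a martingale $h_t$ that starts at $h_0=1$. Let $M_t$ be its moment matrix, with the row and column of each set $S$ scaled by $\theta^{|S|}$. We track the sum $\Phi(M_t)$ of the squares of the negative eigenvalues, using three observations.
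\begin{enumerate}
\item By It\^o's formula, the growth of $\E\,\Phi(M_t)$ depends only on $\Pi_t\,dM_t$, where $\Pi_t$ projects onto the negative eigenspace of $M_t$.
\item Up to truncation error, $dh_t$ is $h_t$ times a polynomial in $x$ of constant degree. Multiplying a density by a monomial only permutes and rescales the columns of its moment matrix. Hence $\Pi_t\,dM_t$ is controlled by $\Pi_tM_t$, whose squared Frobenius norm is $\Phi(M_t)$ itself. The remaining errors are exponentially small, and we bound them by second moment calculations.
\item Decreasing $\theta$ never increases $\Phi$. If $\theta$ decreases fast enough in time, each error is smaller than the inverse of all the growth that comes after it.
\end{enumerate}
The third observation lets us tolerate arbitrarily large constants in the second. This is essential for Theorem~\ref{thm:sk}, whose planted distribution must lie arbitrarily close to its detection threshold.

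\subsection{Related work}

For the Sherrington--Kirkpatrick problem, lower bounds were proved at degree $2$ by Montanari and Sen \cite{MS}, at degree $4$ by Mohanty, Raghavendra and Xu \cite{MRX} and by Kunisky and Bandeira \cite{KB}, and at degree $6$ by Kunisky \cite{Kun}. To our knowledge, the degree $n^\delta$ of \cite{GJJPR} was the highest known.

Bandeira, Kunisky and Wein \cite{BKW} gave evidence of hardness by bounding the low-degree likelihood ratio of the negatively spiked Wishart model. We use their planted distribution, and Lemma~\ref{lem:moments} is a variant of their calculation. The reduction to a random subspace is from \cite{BKW,MRX}. For other rigorous connections between low-degree polynomials and algorithms, see \cite{HKPRSS,HKKLMT}.

For Tensor PCA, Potechin and Rajendran \cite{PR}, \cite[Section 4.3]{Raj} proved that the value is at least about $n^{k/4-\eps}$ at degree $n^{C\eps}$, for small $\eps$ and an unspecified constant $C>0$. They satisfy the norm constraint approximately. An earlier statement appears in \cite{HKPRSS}. For $k\ge3$, Theorem~\ref{thm:tpca} gives the optimal exponent $C=4/(k-2)$, up to a logarithmic factor in the degree. Further upper bounds are in \cite{RRS,WEM,KX}.

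Several of our tools have antecedents. Scaling a moment matrix by degree is used in \cite{GJJPR}. The count in Lemma~\ref{lem:mult} is a weighted form of the degree count for the Kikuchi graphs of \cite{WEM}. Tilting a measure along a Brownian path is the idea behind Eldan's stochastic localization \cite{Eld}. Bounding a negative part through It\^o's formula and Gr\"onwall's inequality is the classical route to comparison theorems for scalar diffusions \cite{IW}. Weights that shrink in time are standard in Cauchy--Kovalevskaya theorems \cite{Nir}.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:mach} states and proves the general theorem. We prove Theorems~\ref{thm:sk} and~\ref{thm:pbv} in Section~\ref{sec:sk}, and Theorem~\ref{thm:tpca} in Section~\ref{sec:tpca}. Section~\ref{sec:future} lists what remains open.

\section{Technical preliminaries}\label{sec:prelim}

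We write $\E_x$ for the uniform average over $\{\pm1\}^n$ and $\E$ for expectation over the Gaussian input. For $S\subseteq[n]$ let $x^S=\prod_{i\in S}x_i$ and $\widehat h(S)=\E_x[h(x)x^S]$. For a tuple $\alpha\in[n]^k$ let $x^\alpha=x_{\alpha_1}\cdots x_{\alpha_k}$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$.

\subsection{Pseudoexpectations}

Let $D\ge2$ be even. A \emph{degree-$D$ pseudoexpectation} is a linear functional $\pE$ on polynomials of degree at most $D$ such that $\pE[1]=1$, $\pE[(x_i^2-1)q]=0$ whenever $\deg q\le D-2$, and $\pE[q^2]\ge0$ whenever $\deg q\le D/2$. The value $\SoS_D(p)$ is the maximum of $\pE[p]$ over these functionals. It is nonincreasing in $D$. Every pseudoexpectation has $\pE[xx^\top]\succeq0$, $\tr\pE[xx^\top]=n$, and $|\pE[x^S]|\le1$ for $|S|\le D$.

For $h:\{\pm1\}^n\to\R$, let $\Lambda_D(h)$ be the matrix with entries $\widehat h(S\triangle R)$, where $|S|,|R|\le D/2$. Define
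\[
\eta_D(h)=\max\{0,-\lambda_{\min}(\Lambda_D(h))\}.
\]

\begin{fact}\label{fact:repair}
Let $\eta=\eta_D(h)$ and $Z=\E_xh+\eta$. Then $Z\ge0$, and every $p$ of degree at most $D$ satisfies
\[
\E_x[(h+\eta)p]\le Z\cdot\SoS_D(p).
\]
\end{fact}

\begin{proof}
The matrix $\Lambda_D(h+\eta)=\Lambda_D(h)+\eta I$ is PSD and all its diagonal entries equal $Z$. If $Z>0$, then $p\mapsto\E_x[(h+\eta)p]/Z$ is a pseudoexpectation. If $Z=0$, then the matrix vanishes and both sides are zero.
\end{proof}

\subsection{Noise stability}

For $r\in[0,1]$, let $\E_r$ denote the average over pairs $(x,x')$ in which $x$ is uniform and the signs $x_ix_i'$ are independent with mean $r$, independently of $x$. The noise stability of $h$ is
\[
\Stab_r(h)=\E_r[h(x)h(x')]=\sum_{U\subseteq[n]}r^{|U|}\,\widehat h(U)^2 .
\]
It is nonnegative and nondecreasing in $r$.

\begin{fact}\label{fact:overlap}
Let $g\sim\mathcal N(0,1)$. For every integer $q\ge0$ we have $0\le\E_r\langle x,x'\rangle^q\le n^{q/2}\,\E(r\sqrt n+g)^q$.
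\end{fact}

\begin{proof}
The even moments of $x_ix'_i$ equal $1$ and the odd moments equal $r$. Each lies between $0$ and the corresponding moment of $\mathcal N(r,1)$. Expand the $q$-th power of the sum and compare term by term.
\end{proof}

\subsection{Gaussian facts}

We use the following standard results.
\begin{enumerate}
\item[(G1)] If $F$ is an $L$-Lipschitz function of a standard Gaussian vector, then $\operatorname{Var}F\le L^2$ and $\Pr[|F-\E F|\ge s]\le2e^{-s^2/2L^2}$ \cite{BLM}.
\item[(G2)] If $X$ is a polynomial of degree at most $d$ in Gaussian variables, then $(\E X^4)^{1/2}\le3^d\,\E X^2$ \cite{OD}.
\item[(G3)] Let $G$ be an $N\times n$ standard Gaussian matrix with $N\le n$. Each of the events $\|G\|\ge\sqrt n+\sqrt N+s$ and $\sigma_N(G)\le\sqrt n-\sqrt N-s$ has probability at most $e^{-s^2/2}$, where $\sigma_N$ is the $N$-th largest singular value \cite{DS}.
\item[(G4)] Let $W\sim\GOE(n)$ have eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Its top $p$ eigenvectors span a uniformly random $p$-dimensional subspace. With high probability $\|W\|=(2+o(1))\sqrt n$. For each $\eps>0$ there is $\gamma\in(0,1)$ such that $\lambda_{\lceil\gamma n\rceil}\ge(2-\eps)\sqrt n$ with high probability \cite{AGZ}.
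\end{enumerate}

\begin{definition}
Let $(B_t)_{t\in[0,1]}$ be a standard Brownian motion with finitely many coordinates $B_{t,a}$. A \emph{polynomial martingale} is a random function $h_t(x)=H(t,B_t,x)$ on $\{\pm1\}^n$, where for each $x$ the function $H(t,B,x)$ is a polynomial in $(t,B)$ with $(\partial_t+\frac12\Delta_B)H=0$. We write $\partial_ah_t$ for its derivative in the coordinate $B_{t,a}$.
\end{definition}

By It\^o's formula, $dh_t=\sum_a\partial_ah_t\,dB_{t,a}$. Applying the It\^o isometry to each Fourier coefficient gives
\begin{equation}\label{eq:isometry}
\sum_a\E\Stab_r(\partial_ah_t)=\frac{d}{dt}\,\E\Stab_r(h_t).
\end{equation}

\section{The machinery}\label{sec:mach}

\subsection{Statement of the machinery}

\begin{definition}\label{def:adm}
Let $k\ge2$ be an integer, $b\ge1$ and $0<\tau\le n/16$. Put $r_0=4\sqrt{\tau/n}$. A polynomial martingale $h_t$ with $h_0=1$ is \emph{$(k,b,\tau)$-admissible} if for every $t\in[0,1]$ there are a random matrix $\Gamma_t$ and random functions $\rho_{t,a}$ with
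\begin{equation}\label{eq:decomp}
\partial_ah_t(x)=\sum_{\alpha\in[n]^k}\Gamma_t[a,\alpha]\,x^\alpha h_t(x)+\rho_{t,a}(x),
\end{equation}
such that the following conditions hold.
\begin{itemize}
\item (Multiplier bound) $\|\Gamma_t\|^2\le b\tau/(n\tau)^{k/2}$ almost surely.
\item (Low-degree bound) $\E\Stab_r(h_t)\le b\,e^{br^2n}$ for all $r\in[0,r_0]$.
\item (Truncation error bound) $\sum_a\E\Stab_{r_0}(\rho_{t,a})\le e^{-8\tau}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:mach}
For all $k\ge2$ and $b\ge1$ there is $c=c(k,b)\in(0,1)$ with the following property. If $h_t$ is $(k,b,\tau)$-admissible and $2\le D\le n$ is even with $D\log(en/D)\le c\tau$, then
\[
\E\,\eta_D(h_1)^2\le n^{-10k}.
\]
\end{theorem}

The constant $b$ need not be small. It affects only the constant $c$.

\subsection{Proving approximate PSD-ness}

For $\theta\in(0,1/2]$, define the $2^n\times2^n$ symmetric matrix
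\[
M_\theta(h)[S,R]=\theta^{|S|+|R|}\,\widehat h(S\triangle R),\qquad S,R\subseteq[n].
\]
Let $\mathbf e_R$ be the standard basis vector indexed by $R$. For a symmetric matrix $M$, let $\Phi(M)$ be the sum of the squares of its negative eigenvalues. If $\Pi$ projects onto the span of the corresponding eigenvectors, then $\Phi(M)=\|\Pi M\|_F^2$.

We state three lemmas, deduce the theorem from them, and then prove them.

\begin{lemma}[Growth of the negative part]\label{lem:ito}
Let $h_t$ be a polynomial martingale with $h_0=1$, and let $\theta_t\in(0,1/2]$ be deterministic, smooth and nonincreasing. Put $M_t=M_{\theta_t}(h_t)$, and let $\Pi_t$ project onto the negative eigenspace of $M_t$. Then
\[
\E\,\Phi(M_t)\le2\int_0^t\sum_a\E\,\|\Pi_sM_{\theta_s}(\partial_ah_s)\|_F^2\,ds .
\]
\end{lemma}

\begin{lemma}[Multiplication by monomials]\label{lem:mult}
Suppose $\sigma:=n\theta^4\ge k$. For every function $h$, orthogonal projector $\Pi$ and $K>0$,
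\[
\sum_{\alpha\in[n]^k}\|\Pi M_\theta(x^\alpha h)\|_F^2\le(K+2)^k(n\sigma)^{k/2}\,\|\Pi M_\theta(h)\|_F^2+n^{3k/2}\sum_{|R|>K\sigma}\|M_\theta(h)\mathbf e_R\|^2 .
\]
\end{lemma}

\begin{lemma}[Frobenius norm bounds]\label{lem:frob}
Let $\sigma=n\theta^4$. For every function $h$ and $K>0$,
\[
\|M_\theta(h)\|_F^2\le e^{\sigma}\Stab_{2\theta^2}(h),\qquad
\sum_{|R|>K\sigma}\|M_\theta(h)\mathbf e_R\|^2\le e^{(3-K)\sigma}\Stab_{4\theta^2}(h).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:mach}]
Choose
\[
K=27b,\qquad\kappa=4b(K+2)^k,\qquad c=\frac{e^{-\kappa}}{3k+b},\qquad\tau_t=\tau e^{-\kappa t},\qquad\theta_t=(\tau_t/n)^{1/4}.
\]
Then $\theta_t\le1/2$ and $4\theta_t^2\le r_0$. The function $D\log(en/D)$ is increasing on $[1,n]$, so the hypothesis on $D$ gives
\begin{equation}\label{eq:tau1}
\tau_t\ge\tau_1\ge(3k+b)\,D\log(en/D)\ge(3k+b)\log(en).
\end{equation}
In particular $\tau_t\ge k$. Let $M_t$ and $\Pi_t$ be as in Lemma~\ref{lem:ito}, and put $u(t)=\E\,\Phi(M_t)$.

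Fix $t$. Vectors $v_\alpha$ in any Euclidean space satisfy $\sum_a\|\sum_\alpha\Gamma_t[a,\alpha]v_\alpha\|^2\le\|\Gamma_t\|^2\sum_\alpha\|v_\alpha\|^2$. Hence \eqref{eq:decomp} gives
\begin{equation}\label{eq:split}
2\sum_a\|\Pi_tM_{\theta_t}(\partial_ah_t)\|_F^2\le4\|\Gamma_t\|^2\sum_\alpha\|\Pi_tM_{\theta_t}(x^\alpha h_t)\|_F^2+4\sum_a\|M_{\theta_t}(\rho_{t,a})\|_F^2 .
\end{equation}
Since $k\ge2$ and $1\le\tau_t\le\tau$, the multiplier bound implies $\|\Gamma_t\|^2(n\tau_t)^{k/2}\le b\tau_t$ and $\|\Gamma_t\|^2\le b$. By Lemma~\ref{lem:mult} with $\sigma=\tau_t$, the first term on the right of \eqref{eq:split} is at most
\[
\kappa\tau_t\,\Phi(M_t)+4bn^{3k/2}\sum_{|R|>K\tau_t}\|M_t\mathbf e_R\|^2 .
\]
We apply Lemma~\ref{lem:frob} and the low-degree bound at $r=4\theta_t^2$, where $r^2n=16\tau_t$. Using $b\le e^{b\tau_t}$, we get
\[
\E\sum_{|R|>K\tau_t}\|M_t\mathbf e_R\|^2\le e^{(3-K)\tau_t}\cdot b\,e^{16b\tau_t}\le e^{(3-10b)\tau_t}\le e^{-7\tau_t}.
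\]
Lemma~\ref{lem:frob} and the truncation error bound give
\[
\sum_a\E\|M_{\theta_t}(\rho_{t,a})\|_F^2\le e^{\tau_t-8\tau}\le e^{-7\tau_t}.
\]
Substituting these estimates into Lemma~\ref{lem:ito}, we obtain
\[
u(t)\le\int_0^t\Big(\kappa\tau_s\,u(s)+8bn^{3k/2}e^{-7\tau_s}\Big)\,ds .
\]
The function $u$ is bounded on $[0,1]$, and $\int_s^1\kappa\tau_v\,dv=\tau_s-\tau_1\le\tau_s$. By Gr\"onwall's inequality,
\[
u(1)\le8bn^{3k/2}\int_0^1e^{-7\tau_s}e^{\tau_s}\,ds\le8bn^{3k/2}e^{-6\tau_1}.
\]

It remains to remove the weights. We have $M_1\succeq-\Phi(M_1)^{1/2}I$. The principal submatrix of $M_1$ on sets of size at most $D/2$ is $\Theta\Lambda_D(h_1)\Theta$, where $\Theta=\operatorname{diag}(\theta_1^{|S|})$. Therefore $\eta_D(h_1)^2\le\theta_1^{-2D}\Phi(M_1)$. By \eqref{eq:tau1},
\[
\theta_1^{-2D}=(n/\tau_1)^{D/2}\le(n/D)^{D/2}\le e^{\tau_1}.
\]
Using \eqref{eq:tau1} once more,
\[
\E\,\eta_D(h_1)^2\le8bn^{3k/2}e^{-5\tau_1}\le8bn^{3k/2}(en)^{-15k-5b}\le n^{-10k}.\qedhere
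\]
\end{proof}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:ito}]
Let $f:\R\to\R$ be smooth, with $f=0$ on $[0,\infty)$ and $0\le f''\le2$. Then $0\le f(\mu)\le\min(\mu,0)^2$ and $\mu f'(\mu)\ge0$ for all $\mu$.

Put $F(M)=\tr f(M)$. This is a $C^2$ function on symmetric matrices, with gradient $f'(M)$. If $M$ has eigenvalues $\mu_i$ and orthonormal eigenvectors $v_i$, the Daleckii--Krein formula \cite[Section V.3]{Bha} gives, for symmetric $E$,
\[
\nabla^2F(M)[E,E]=\sum_{i,j}\frac{f'(\mu_i)-f'(\mu_j)}{\mu_i-\mu_j}\,(v_i^\top Ev_j)^2 .
\]
The quotient is read as $f''(\mu_i)$ when $\mu_i=\mu_j$. Each quotient lies in $[0,2]$, and it vanishes if both $\mu_i$ and $\mu_j$ are nonnegative. Thus, if $\Pi$ projects onto the negative eigenspace of $M$,
\begin{equation}\label{eq:hess}
\nabla^2F(M)[E,E]\le2\|\Pi E\|_F^2+2\|E\Pi\|_F^2=4\|\Pi E\|_F^2 .
\end{equation}

Let $J=\operatorname{diag}(|S|)$. Then
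\[
dM_t=\sum_aM_{\theta_t}(\partial_ah_t)\,dB_{t,a}+\frac{\dot\theta_t}{\theta_t}(JM_t+M_tJ)\,dt .
\]
Apply It\^o's formula to $F(M_t)$. The $dt$ term above contributes $2(\dot\theta_t/\theta_t)\tr\big(JM_tf'(M_t)\big)$. This is nonpositive, because $\dot\theta_t\le0$ and both $J$ and $M_tf'(M_t)$ are PSD. The stochastic integral has mean zero, as its integrand grows at most polynomially in $B_t$. Also $F(M_0)=0$, since $M_0=\operatorname{diag}(\theta_0^{2|S|})$. By \eqref{eq:hess},
\[
\E F(M_t)\le2\int_0^t\sum_a\E\,\|\Pi_sM_{\theta_s}(\partial_ah_s)\|_F^2\,ds .
\]
The right side does not depend on $f$. Take a sequence of such functions $f$ converging pointwise to $\min(\mu,0)^2$ and apply Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mult}]
For $R\subseteq[n]$ and $\alpha\in[n]^k$, let $R\triangle\alpha$ be the set obtained by toggling the membership of $\alpha_1,\dots,\alpha_k$ in turn. For fixed $\alpha$, the map $R\mapsto R\triangle\alpha$ is a bijection. From the definition of $M_\theta$,
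\[
M_\theta(x^\alpha h)\,\mathbf e_{R\triangle\alpha}=\theta^{|R\triangle\alpha|-|R|}\,M_\theta(h)\,\mathbf e_R .
\]
Summing over columns,
\[
\sum_\alpha\|\Pi M_\theta(x^\alpha h)\|_F^2=\sum_Rw(R)\,\|\Pi M_\theta(h)\mathbf e_R\|^2,\qquad w(R)=\sum_\alpha\theta^{2(|R\triangle\alpha|-|R|)}.
\]
One toggle applied to a set of size $s$ has total weight $(n-s)\theta^2+s\theta^{-2}$. This is at most $\sqrt{n\sigma}\,(1+s/\sigma)$, and it is also at most $n\theta^{-2}\le n^{3/2}$. If $|R|\le K\sigma$, then all intermediate sets have size $s\le K\sigma+k\le(K+1)\sigma$, so $w(R)\le(K+2)^k(n\sigma)^{k/2}$. For the other sets we use $w(R)\le n^{3k/2}$ and drop $\Pi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frob}]
Let $p,q\ge0$ with $p+q\le1$. If $S\triangle R=U$, then each element of $U$ lies in exactly one of $S$ and $R$, and each other element lies in both or in neither. Hence
\[
\sum_{S,R}p^{|S|}q^{|R|}\,\widehat h(S\triangle R)^2=\sum_U(p+q)^{|U|}(1+pq)^{n-|U|}\,\widehat h(U)^2\le e^{npq}\Stab_{p+q}(h).
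\]
The choice $p=q=\theta^2$ gives the first bound. For the second, take $p=\theta^2$ and $q=3\theta^2$, and note that $3^{|R|}\ge e^{K\sigma}$ when $|R|>K\sigma$.
\end{proof}

\section{The Sherrington--Kirkpatrick Hamiltonian}\label{sec:sk}

Fix $\gamma,\zeta\in(0,1)$, and assume throughout this section that $n$ is large in terms of them. Let $N=\lfloor(1-\gamma)n\rfloor$. For $G\in\R^{N\times n}$, let
\[
\val_D(G)=\min_{\pE}\pE\|Gx\|^2=-\SoS_D(-\|Gx\|^2)\ge0,
\]
where the minimum is over degree-$D$ pseudoexpectations. The main step is the following.

\begin{proposition}\label{prop:wishart}
There is $\delta=\delta(\gamma,\zeta)>0$ such that, if $G$ has independent standard Gaussian entries, then with probability $1-e^{-\Omega(n)}$ we have $\val_D(G)\le4\zeta n^2$ for all even $2\le D\le\delta n$.
\end{proposition}

\subsection{Pseudo-calibration}

Put $z=\zeta-1\in(-1,0)$. We use the two distributions of \cite{BKW}.
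\begin{itemize}
\item Random distribution: the rows of $G$ are independent samples from $\mathcal N(0,I)$.
\item Planted distribution: $x\in\{\pm1\}^n$ is uniform, and the rows of $G$ are independent samples from $\mathcal N(0,I+zxx^\top/n)$.
\end{itemize}
For $t\in[0,1]$ and $y\in\R^N$, define polynomials $P_j(t,y)$ by the expansion at $w=0$ of
\[
L_w(t,y)=(1+wt)^{-N/2}\exp\Big(\frac{w\|y\|^2}{2(1+wt)}\Big)=\sum_{j\ge0}w^jP_j(t,y).
\]
Then $P_j$ has degree $2j$ in $y$, with $P_0=1$ and $P_1=(\|y\|^2-Nt)/2$. Also $P_j(0,0)=0$ for $j\ge1$. Given $x$, the likelihood ratio of the planted distribution to the random one is $L_z(1,Gx/\sqrt n)$.

Let $G_t$ be a standard Brownian motion in $\R^{N\times n}$, with coordinates $a=(u,i)$. Write $P_{j,t}(x)=P_j(t,G_tx/\sqrt n)$. Our signed density is the truncated likelihood ratio
\[
h_t=\sum_{j=0}^Tz^jP_{j,t},\qquad T=\lfloor\gamma n/8\rfloor .
\]

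\begin{lemma}\label{lem:poly}
Each $P_{j,t}$ is a polynomial martingale. With $C_j=\frac1{j!}\prod_{l=0}^{j-1}(N/2+l)$,
\begin{equation}\label{eq:cov}
\E[P_{i,t}(x)P_{j,t}(x')]=\mathbf 1_{i=j}\,C_j\,\big(t\langle x,x'\rangle/n\big)^{2j}.
\end{equation}
Moreover,
\begin{equation}\label{eq:grad}
\partial_{(u,i)}h_t=\frac{z}{(1+zt)n}\sum_{l=1}^nG_t[u,l]\,x_lx_i\,h_t-\frac{z^{T+1}}{1+zt}\,\partial_{(u,i)}P_{T+1,t}.
\end{equation}
\end{lemma}

\begin{proof}
For $w\ge0$, a Gaussian integral gives
\[
L_w(t,y)=\E_{\xi\sim\mathcal N(0,wI_N)}\exp\big(\langle\xi,y\rangle-t\|\xi\|^2/2\big).
\]
So $L_w$, and hence each $P_j$, is annihilated by $\partial_t+\frac12\Delta_y$. Since $\|x\|^2=n$, the Laplacian in $G$ of a function of $y=Gx/\sqrt n$ equals its Laplacian in $y$. This proves the first claim.

Let $y=G_tx/\sqrt n$, $y'=G_tx'/\sqrt n$ and $\omega=\langle x,x'\rangle/n$. For small $w,w'\ge0$, the same representation gives
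\[
\E[L_w(t,y)L_{w'}(t,y')]=\E_{\xi,\xi'}e^{t\omega\langle\xi,\xi'\rangle}=(1-ww't^2\omega^2)^{-N/2}.
\]
For complex $|w|\le1/10$ we have $|L_w(t,y)|\le2^Ne^{\|y\|^2/8}$. Both sides are therefore analytic near $(0,0)$, and we may compare coefficients. This gives \eqref{eq:cov}.

Finally, $(1+wt)\nabla_yL_w=wyL_w$, so $\nabla_yP_j+t\nabla_yP_{j-1}=yP_{j-1}$ for $j\ge1$. Multiply by $z^j$ and sum over $1\le j\le T+1$ to get
\[
(1+zt)\nabla_yh_t=zy\,h_t-z^{T+1}\nabla_yP_{T+1}.
\]
Now \eqref{eq:grad} follows from $\partial_{(u,i)}=(x_i/\sqrt n)\,\partial_{y_u}$.
\end{proof}

\subsection{Verifying the conditions}

Define $m_j(r)=C_j\,\E_r(\langle x,x'\rangle/n)^{2j}\ge0$. By \eqref{eq:cov},
\begin{equation}\label{eq:stabh}
\E\Stab_r(P_{j,t})=t^{2j}m_j(r),\qquad\E\Stab_r(h_t)=\sum_{j=0}^T(zt)^{2j}m_j(r).
\end{equation}

\begin{lemma}\label{lem:moments}
For all $r\in[0,1]$, $\displaystyle\ \sum_{j=0}^{T+1}e^{\gamma j/4}m_j(r)\le\frac2{\sqrt\gamma}\,e^{2r^2n/\gamma}$.
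\end{lemma}

\begin{proof}
For $j\le T+1$ we have $C_j\le(N/2+T)^j/j!$. Also
\[
e^{\gamma/4}\,\frac{N+2T}{n}\le e^{\gamma/4}(1-3\gamma/4)\le e^{-\gamma/2}\le1-\gamma/4=:\beta .
\]
By Fact~\ref{fact:overlap}, the sum is at most
\[
\E\exp\Big(\frac\beta2(r\sqrt n+g)^2\Big)=(1-\beta)^{-1/2}\exp\Big(\frac{\beta r^2n}{2(1-\beta)}\Big)\le\frac2{\sqrt\gamma}\,e^{2r^2n/\gamma}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:adm}
The martingale $h_t$ is $(2,b,\tau)$-admissible for $b=\max\{16/\zeta^2,\,2/\gamma\}$ and $\tau=\gamma^3n/2000$.
\end{lemma}

\begin{proof}
Fix $t$, and let $\mathcal E$ be the event $\|G_t\|\le4\sqrt n$. By (G3), $\Pr[\mathcal E^c]\le e^{-2n}$. On $\mathcal E$ we use \eqref{eq:grad} as the decomposition \eqref{eq:decomp}, so that
\[
\Gamma_t=\frac{z}{(1+zt)n}\,G_t\otimes I_n,\qquad\rho_{t,a}=-\frac{z^{T+1}}{1+zt}\,\partial_aP_{T+1,t}.
\]
On $\mathcal E^c$ we take $\Gamma_t=0$ and $\rho_{t,a}=\partial_ah_t$.

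\emph{Multiplier bound.} Since $|z|<1$ and $1+zt\ge\zeta$, we have $\|\Gamma_t\|^2\le16/(\zeta^2n)\le b\tau/(n\tau)$.

\emph{Low-degree bound.} This is immediate from \eqref{eq:stabh} and Lemma~\ref{lem:moments}.

\emph{Truncation error bound.} By \eqref{eq:isometry} and \eqref{eq:stabh}, the event $\mathcal E$ contributes at most
\[
2(T+1)\,\zeta^{-2}\,m_{T+1}(r_0).
\]
Each Fourier coefficient $X$ of $\partial_ah_t$ is a polynomial of degree at most $2T$ in $G_t$. By Cauchy--Schwarz and (G2),
\[
\E[X^2\mathbf 1_{\mathcal E^c}]\le e^{-n}\,9^T\,\E X^2\le e^{-n/2}\,\E X^2 .
\]
So, again by \eqref{eq:isometry} and \eqref{eq:stabh}, the event $\mathcal E^c$ contributes at most $2Te^{-n/2}\sum_{j\le T}m_j(r_0)$. Now use Lemma~\ref{lem:moments}, with $r_0^2n=16\tau$ and $T+1\ge\gamma n/8$:
\[
\sum_a\E\Stab_{r_0}(\rho_{t,a})\le\frac{4(T+1)}{\sqrt\gamma}\Big(\zeta^{-2}e^{-\gamma^2n/32}+e^{-n/2}\Big)e^{32\tau/\gamma}.
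\]
For large $n$ this is at most $e^{-8\tau}$, because $32\tau/\gamma+8\tau\le\gamma^2n/50$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Proposition~\ref{prop:wishart}]
Choose $\delta\in(0,1)$ with $\delta\log(e/\delta)\le c(2,b)\gamma^3/2000$. By monotonicity it suffices to treat the largest even $D\le\delta n$. Write $G=G_1$, $h=h_1$, $\eta=\eta_D(h)$, $Z=\E_xh+\eta$ and $\val=\val_D(G)$.

Theorem~\ref{thm:mach} and Lemma~\ref{lem:adm} give $\E\eta^2\le n^{-20}$. We have $\E h(x)=1$ for every $x$, and $(\E_xh)^2=\Stab_0(h)$. So \eqref{eq:stabh} and Lemma~\ref{lem:moments} at $r=0$ give
\[
\E Z\ge1,\qquad\E Z^2\le4/\sqrt\gamma+2n^{-20}\le5/\sqrt\gamma .
\]

By Fact~\ref{fact:repair} applied to $-\|Gx\|^2$, we have $Z\ge0$ and
\[
Z\cdot\val\le\E_x\big[h\,\|Gx\|^2\big]+\eta\,\|G\|_F^2 .
\]
Since $\|Gx\|^2=n(N+2P_{1,1}(x))$, equation \eqref{eq:cov} shows that $\E[h(x)\|Gx\|^2]=n(N+zN)=\zeta Nn$. By Cauchy--Schwarz, $\E[\eta\|G\|_F^2]=o(1)$. As $N\le(1-\gamma)n$, we conclude that $\E[Z\cdot\val]\le\zeta n^2$.

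It follows that $\E[Z\mathbf 1_{\val>2\zeta n^2}]\le1/2$, and hence $\E[Z\mathbf 1_{\val\le2\zeta n^2}]\ge1/2$. By Cauchy--Schwarz,
\begin{equation}\label{eq:const}
\Pr[\val\le2\zeta n^2]\ge\frac1{4\,\E Z^2}\ge\frac{\sqrt\gamma}{20}.
\end{equation}

We boost this probability by concentration. The function $\sqrt{\val_D(G)}$ is the minimum of $\|GX^{1/2}\|_F$ over the feasible matrices $X=\pE[xx^\top]$, all of which have trace $n$. So it is $\sqrt n$-Lipschitz in the Frobenius norm. By (G1), it lies within $\sqrt\zeta\,n/4$ of its mean with probability at least $1-2e^{-\zeta n/32}$. For large $n$, this event intersects the event in \eqref{eq:const}. Therefore, on this event, $\sqrt{\val}\le(\sqrt2+\frac12)\sqrt\zeta\,n\le2\sqrt\zeta\,n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pbv}]
Apply Proposition~\ref{prop:wishart} with $\zeta=\eps\gamma^2/64$. The kernel $V$ of $G$ is a uniformly random subspace of dimension $n-N=\lceil\gamma n\rceil$. Since $\sqrt n-\sqrt N\ge\gamma\sqrt n/2$, (G3) gives $\sigma_N(G)\ge\gamma\sqrt n/4$ with probability $1-e^{-\Omega(n)}$. In that case $G^\top G\succeq(\gamma^2n/16)(I-\Pi_V)$. The pseudoexpectation attaining $\val_D(G)$ then satisfies
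\[
\pE[x^\top(I-\Pi_V)x]\le\frac{16}{\gamma^2n}\cdot4\zeta n^2=\eps n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sk}]
We may assume $\eps<1$. By (G4), there is $\gamma\in(0,1)$ such that with high probability $\lambda_{\lceil\gamma n\rceil}\ge(2-\eps/2)\sqrt n$ and $\lambda_n\ge-3\sqrt n$. Let $V$ be the span of the top $\lceil\gamma n\rceil$ eigenvectors. Then
\[
W\succeq(2-\eps/2)\sqrt n\,I-5\sqrt n\,(I-\Pi_V).
\]
The subspace $V$ is uniformly random, so we can apply Theorem~\ref{thm:pbv} with error $\eps/10$. With high probability, for each even $D\le\delta n$ it gives a degree-$D$ pseudoexpectation with $\pE[x^\top(I-\Pi_V)x]\le\eps n/10$. This pseudoexpectation has $\pE[x^\top Wx]\ge(2-\eps)n^{3/2}$.

The last assertion follows because $\eps$ is arbitrary and $\SoS_D(x^\top Wx)\le n\|W\|$.
\end{proof}

\section{Tensor PCA}\label{sec:tpca}

Let $c=c(k,2)$ be the constant from Theorem~\ref{thm:mach}, and set
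\[
\tau=\frac{D\log(en/D)}{c},\qquad T=\lfloor12\tau\rfloor,\qquad\lambda^2=\frac{c_0\,\tau}{(n\tau)^{k/2}},\qquad c_0=e^{-4}(58k)^{-k/2}.
\]
If $c_k$ is small enough, then $D\le c_kn$ ensures $1\le\tau\le n/16$.

\subsection{Pseudo-calibration}

The planted distribution adds $\lambda x^{\otimes k}$ to a Gaussian tensor, for a uniform $x\in\{\pm1\}^n$. Let $B_t$ be a standard Brownian motion in $\R^{[n]^k}$. Define polynomial martingales $Q_{j,t}$ and $h_t$ by
\[
\exp\big(w\langle B_t,x^{\otimes k}\rangle-w^2tn^k/2\big)=\sum_{j\ge0}w^jQ_{j,t}(x),\qquad h_t=\sum_{j=0}^T\lambda^jQ_{j,t}.
\]
The generating function gives $h_0=1$, $Q_{1,t}(x)=\langle B_t,x^{\otimes k}\rangle$, and
\begin{equation}\label{eq:herm}
\partial_\alpha Q_{j,t}=x^\alpha Q_{j-1,t},\qquad\E[Q_{i,t}(x)Q_{j,t}(x')]=\mathbf 1_{i=j}\,\frac{\big(t\langle x,x'\rangle^k\big)^j}{j!}.
\end{equation}

\subsection{Verifying the conditions}

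\begin{lemma}\label{lem:tadm}
The martingale $h_t$ is $(k,2,\tau)$-admissible.
\end{lemma}

\begin{proof}
By \eqref{eq:herm}, $\partial_\alpha h_t=\lambda x^\alpha h_t-\lambda^{T+1}\partial_\alpha Q_{T+1,t}$. We take $\Gamma_t=\lambda I$, which satisfies the multiplier bound.

In this section let $m_j(r)=\lambda^{2j}\,\E_r\langle x,x'\rangle^{kj}/j!\ge0$, so that $\E\Stab_r(\lambda^jQ_{j,t})=t^jm_j(r)$. Let $r\le r_0$ and $1\le j\le T+1$. Then $r^2n+j\le29\tau$. We use Fact~\ref{fact:overlap}, Minkowski's inequality and the bound $(\E|g|^q)^{1/q}\le\sqrt q$. Since $(r\sqrt n+\sqrt{kj})^2\le2k(r^2n+j)$,
\[
m_j(r)\le\frac1{j!}\Big(\lambda^2n^{k/2}\big(r\sqrt n+\sqrt{kj}\big)^k\Big)^j\le\frac{e^{-4j}(r^2n+j)^j}{j!}\le e^{r^2n-3j}.
\]
The last step uses $v^j/j!\le e^v$. Together with $m_0=1$, this gives $\E\Stab_r(h_t)\le2e^{r^2n}$, which implies the low-degree bound. By \eqref{eq:isometry}, the truncation error is at most
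\[
(T+1)\,m_{T+1}(r_0)\le e^{16\tau-2(T+1)}\le e^{-8\tau}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tpca}]
Write $A=B_1$, $h=h_1$, $\eta=\eta_D(h)$, $Z=\E_xh+\eta$ and $F=\SoS_D(\langle A,x^{\otimes k}\rangle)$. By Theorem~\ref{thm:mach} and Lemma~\ref{lem:tadm}, $\E\eta^2\le n^{-10k}$. With the low-degree bound at $r=0$, this gives $1\le\E Z\le2$ and $\E Z^2\le5$. By Fact~\ref{fact:repair} and \eqref{eq:herm},
\[
\E[ZF]\ge\E\,\E_x\big[(h+\eta)\,Q_{1,1}\big]\ge\lambda n^k-1 .
\]

Since $|\pE[x^\alpha]|\le1$, the function $F$ is $n^{k/2}$-Lipschitz in $A$. So (G1) and Cauchy--Schwarz give
\[
\E[ZF]\le\E Z\cdot\E F+\sqrt5\,n^{k/2}.
\]
As $\tau\le n$, we have
\[
\lambda n^k=\sqrt{c_0}\;n^{3k/4}\tau^{1/2-k/4}\ge\sqrt{c_0n}\;n^{k/2}.
\]
Hence $\E F\ge\lambda n^k/3$ for large $n$. By (G1) again, $F\ge\lambda n^k/4$ with probability $1-e^{-\Omega(n)}$. Substituting the value of $\tau$ and dividing by $n^{k/2}$ completes the proof.
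\end{proof}

\section{Future work}\label{sec:future}

\paragraph{Parameter dependence.}
The proof of Theorem~\ref{thm:sk} gives a constant $\delta$ that is exponentially small in a power of $1/\eps$. We do not know whether a polynomial dependence holds. We also do not know whether the logarithm in Theorem~\ref{thm:tpca} can be removed.

\paragraph{Exact constraints.}
Theorem~\ref{thm:pbv} places the Boolean vector close to a subspace of linear dimension. At the lower degree $n^{\Omega(\eps)}$, the result of \cite{GJJPR} places it exactly inside a subspace of dimension $n^{2/3+\eps}$. Neither statement implies the other. The conjectures in \cite[Section 8.2]{Raj} on Planted Affine Planes with $n^{2-\eps}$ vectors and on Maximum Cut in random regular graphs are not settled here.

\end{document}
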